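\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{model}[theorem]{Model}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\pF}{\widetilde{\mathbb F}}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cx}{\preceq_{\mathrm{cx}}}
\DeclareMathOperator{\tr}{tr}

\title{Efficient Certificates of Anti-Concentration\\ for Every Subgaussian Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
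A distribution on $\R^d$ is anti-concentrated if no thin slab carries much of its mass. Many algorithms for list-decodable learning and for clustering need this property to have a low-degree sum-of-squares (SoS) proof. Proofs of constant degree were known for rotationally invariant distributions. Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan obtained degree $O(\log d)$ for distributions with almost independent coordinates.

We show that the anti-concentration of \emph{every} subgaussian distribution has an SoS proof whose degree does not depend on the dimension, with arbitrarily small loss. If every slab of half-width $\delta+\gamma$ has mass at most $\beta$, then constant-degree SoS certifies, on polynomially many samples, that every slab of half-width $\delta$ contains at most a $\beta+\eps$ fraction of them. This gives polynomial-time list-decodable regression for all subgaussian distributions down to the information-theoretic threshold. It also gives polynomial-time robust clustering of anti-concentrated subgaussian mixtures with arbitrary covariances under mean or spectral separation.

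The proof is a rounding algorithm. It turns a pseudo-distribution on the sphere into a true distribution and approximately preserves the low-order even moment forms of all subgaussian distributions at once. Its main step is one reweighting of degree $2r$ that reduces the expected variance of every bounded quadratic form to $O(1/r)$, with no factor of $\log d$.
\end{abstract}

\section{Introduction}

The anti-concentration of a random vector $X\in\R^d$ is measured by its small-ball function
\[
\beta_X(\delta)=\sup_{|u|=1}\Pr\big[|\ip{X,u}|\le\delta\big].
\]
A standard Gaussian has $\beta_X(\delta)\le\delta$. For points $x_1,\dots,x_n$, the empirical version of $\beta_X(\delta)$ is the maximum of $\frac1n\sum_i w_i$ subject to
\begin{equation}\label{eq:program}
\cA_\delta=\Big\{\ |v|^2=1;\qquad w_i^2=w_i\ \text{ and }\ w_i\ip{x_i,v}^2\le w_i\delta^2\ \text{ for all } i\in[n]\ \Big\}.
\end{equation}

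This maximum is hard to compute in the worst case~\cite{HM13}. Karmalkar, Klivans and Kothari~\cite{KKK19} and Raghavendra and Yau~\cite{RY20} found that a low-degree sum-of-squares proof of anti-concentration for random samples yields an algorithm for list-decodable regression. The same tool was then used for subspace recovery~\cite{BK21}, covariance estimation~\cite{IK22}, and clustering and learning Gaussian mixtures~\cite{BK20,DHKK20,BDJ22}. These works construct their certificates from rotational invariance. Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan~\cite{BKRTV24} asked for a certificate that serves all applications and a broad class of distributions. They analyzed the program~\eqref{eq:program} and bounded it in degree $O_\delta(\log d)$ when the coordinates of $X$ are almost independent.

For \emph{concentration}, no such structure is needed. Diakonikolas, Hopkins, Pensia and Tiegel~\cite{DHPT25} proved that every subgaussian distribution is certifiably subgaussian. This suggests the following question.
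\begin{quote}\centering
\emph{If a subgaussian distribution is anti-concentrated,\\ must this fact have a low-degree sum-of-squares proof?}
\end{quote}
We show that it must. The degree is independent of the dimension, and the certified bound can be made arbitrarily close to the true one.

\subsection{Our Results}

\begin{definition}[Subgaussian vectors]
A random vector $X\in\R^d$ is \emph{$K$-subgaussian} if $\Pr[|\ip{X,u}|>s]\le 2e^{-s^2/2K^2}$ for all unit vectors $u$ and all $s\ge0$.
\end{definition}

We assume no symmetry, independence, convexity or isoperimetry. The vector may be discrete, and it need not be centered or isotropic.

\begin{theorem}[Certificates for all subgaussian distributions, informal version of Theorem~\ref{thm:main}]
Let $x_1,\dots,x_n$ be i.i.d.\ samples of a $K$-subgaussian vector $X$, and let $\delta,\gamma,\eps>0$. There is a degree $t$, depending only on $K/\gamma$ and $\eps$, such that for $n\ge\mathrm{poly}(d)$, with high probability,
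\[
\cA_\delta\ \vdash_t\ \frac1n\sum_{i}w_i\le\beta_X(\delta+\gamma)+\eps .
\]
\end{theorem}

The true optimum of the program is at least $\beta_X(\delta)-o(1)$, so the only losses are $\gamma$ and $\eps$.

\begin{remark}[Comparison to prior work]
Suppose that $K=O(1)$ and $\beta_X(2\delta)=O(\delta)$. Then we certify the bound $O(\delta)$ in degree $\exp(\widetilde O(1/\delta^2))$ from $d^{\widetilde O(1/\delta^2)}$ samples.
\begin{enumerate}
\item To our knowledge, no certificate of degree $d^{o(1)}$ was known in this generality.
\item The degree in~\cite{BKRTV24} is $\log d$ times a double exponential in $1/\delta$, and the running time is quasi-polynomial. Some of their examples have heavier tails than a Gaussian. Section~\ref{sec:heavy} gives dimension-free certificates for those examples too.
\item For Gaussians, degree $\mathrm{poly}(1/\delta)$ is enough~\cite{KKK19,RY20}. We do not know whether this holds for all subgaussian distributions.
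\end{enumerate}
\end{remark}

The certificate follows from a more general statement: constant-degree SoS cannot be fooled about the even moments of a subgaussian distribution.

\begin{theorem}[Oblivious rounding, informal version of Theorem~\ref{thm:round}]
Let $K\ge1$ and let $k$ be even. A polynomial-time algorithm converts any pseudo-distribution $\pE$ of degree $(Kk)^{O(k)}/\eps^4$ over unit vectors $v$ into a random unit vector $u$ such that, for every $K$-subgaussian $X$ and every even $j\le k$,
\[
\Big|\,\E_u\E_X\ip{X,u}^j-\pE\,\E_X\ip{X,v}^j\Big|\le\eps .
\]
The algorithm does not see $X$.
\end{theorem}

In particular, SoS is a polynomial-time approximation scheme for the $2\to k$ norm of any isotropic subgaussian distribution. The result of~\cite{DHPT25} gives a factor $O(K\sqrt k)$. Without a tail assumption, the exponential time hypothesis rules out every constant factor, even for $k=4$~\cite{BBH12}.

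\subsection{Applications}

\paragraph{Clustering mixtures with arbitrary covariances.}
Two components are separated if along some direction either their means are many standard deviations apart or their variances have a large ratio.

\begin{theorem}[Clustering, informal version of Theorem~\ref{thm:cluster}]
Consider a uniform mixture of a constant number of pairwise separated components, each an affine image of an isotropic, anti-concentrated subgaussian distribution. It can be clustered to any constant accuracy in polynomial time, even if a small constant fraction of the samples is corrupted.
\end{theorem}

\paragraph{List-decodable regression.}
Here an $\alpha$ fraction of the data follows a linear model with covariates distributed as $X$, and the rest is adversarial. Short lists exist when $X$ is anti-concentrated at a level below $\alpha$. They need not exist when a hyperplane has mass $\alpha$~\cite{KKK19}. For subgaussian covariates, polynomial-time algorithms reach this threshold.

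\begin{theorem}[List-decodable regression, informal version of Theorem~\ref{thm:regression}]
Let $X$ be subgaussian with $\beta_X(\delta)\le\alpha-\tau$ for constants $\delta,\tau>0$. A polynomial-time algorithm outputs $O(1/\tau)$ vectors, one of which is within any prescribed constant distance of the true regressor.
\end{theorem}

\subsection{Technical Overview}

\paragraph{Why moment bounds are not enough.}
The indicator of a slab lies below an even polynomial $p$ of constant degree, so it suffices to bound $\pE\,\E_X p(\ip{X,v})$. The coefficients of $p$ are large and of both signs. We must therefore control all low moments jointly and to high accuracy, and bounds that lose constant factors do not help. We do this by producing a true random direction with almost the same moments.

\paragraph{Subgaussian moments are built from bounded quadratic forms.}
After scaling and symmetrizing, a subgaussian vector is the starting point of a martingale with bounded diffusion matrix that ends at a standard Gaussian $G$. This follows from work of van Handel~\cite{vH25} and of Hua, Song and Tudose~\cite{HST26}. It\^o's formula then gives
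\[
\E\ip{X,v}^j=\E\ip{G,v}^j-\tbinom j2\,\E\big[(v^\top Nv)\,\ip{Y,v}^{j-2}\big],
\]
where $N$ is a random matrix with $0\preceq N\preceq I$ and $Y$ is again subgaussian. Suppose that $v^\top Nv$ were close to a constant $h(N)$ under the pseudo-distribution, for most $N$. The last expectation would then be close to a moment of order $j-2$ of the subgaussian vector $h^{1/(j-2)}Y$, and we could induct.

\paragraph{Pinning all quadratic forms at once.}
A single quadratic form can be fixed by reweighting~\cite{BKS17}. We need to fix most members of an arbitrarily large family. Entropy arguments can do this, but they pay the entropy of a $d\times d$ density matrix, which may be $\log d$. Theorem~\ref{thm:pin} removes this factor.

Think of $v^{\otimes r}$ as a quantum state, so that a random reweighting is a measurement of that state. The pseudo-moments of degree $6r$ define a channel that makes two approximate copies of the state. This channel retains each bounded quadratic form up to squared error $O(1/r)$. We copy repeatedly along a binary tree and make a very weak measurement at every leaf. Consider an eigenfunction of the channel with eigenvalue $\lambda$. If $2\lambda^2>1$, which is the Kesten--Stigum condition~\cite{KS66}, the growth in the number of leaves outweighs the decay of the signal, and the noise added at the leaves is averaged away. The tree has depth $O(r\log d)$. However, the whole tree is still one measurement of $v^{\otimes r}$, so its outcomes are polynomials of degree only $2r$.

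\subsection{Related Work}

Certificates of concentration are known for Poincar\'e~\cite{KSS18}, subgaussian~\cite{DHPT25} and log-concave~\cite{Sto26} distributions. Hopkins and Tiegel~\cite{HT26} give polynomial approximation factors for worst-case $2\to k$ norms. Jia and Vijayaraghavan~\cite{JV26} show that low-degree moments can miss concentrated sets whose mass vanishes with the dimension. Like~\cite{BKRTV24,DHPT25}, we obtain our certificate through duality.

Reweighting of pseudo-distributions is due to Barak, Kothari and Steurer~\cite{BKS17} and extends global correlation rounding~\cite{BRS11}. De Finetti theorems with a $\log d$ dependence appear in~\cite{BH13}, and a dimension-free one in Hilbert--Schmidt norm in~\cite{JWX26}. Our copying channel is a form of the Petz recovery map~\cite{Pet86,BK02}. For true distributions, the closely related pretty good measurement estimates many observables at once, which is the basis of recent dimension-free shadow tomography~\cite{JHL26,GPS26}. That measurement is built from the probabilities of individual states, so it is not available for a pseudo-distribution. The tree takes its place.

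\paragraph{Organization of the paper.}
Section~\ref{sec:program} proves the main theorem from the rounding theorem, which is established in Sections~\ref{sec:structure} and~\ref{sec:reweight}. Sections~\ref{sec:cluster} and~\ref{sec:regression} contain the applications. Section~\ref{sec:heavy} treats heavier tails.

\section{Preliminaries}

We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms. Throughout, $d\ge2$ and $G\sim\mathcal N(0,I_d)$. Running times count real arithmetic operations, and we treat semidefinite programs and eigendecompositions as exactly solvable in polynomial time.

\subsection{Sums of squares and pseudo-distributions}

For a system $\cA=\{g_i\ge0,\ h_j=0\}$, the notation $\cA\vdash_t f\ge0$ means that $f=s_0+\sum_is_ig_i+\sum_jr_jh_j$, where the $s_i$ are sums of squares, the $r_j$ are polynomials, and every term has degree at most $t$. A \emph{degree-$t$ pseudo-distribution satisfying $\cA$} is a linear functional $\pE$ on polynomials of degree at most $t$ such that $\pE1=1$ and $\pE f\ge0$ for all such $f$. We take $t$ even. A pseudo-distribution \emph{on the sphere} is one satisfying $\{|v|^2=1\}$, and in that setting we identify polynomials modulo $|v|^2-1$.

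Pseudo-distributions obey the Cauchy--Schwarz inequality, also after averaging over auxiliary randomness. In particular, $|\pE\ip{T,v^{\otimes j}}|\le\|T\|_F$ on the sphere when $2j\le t$.

\begin{fact}[Boundedness and duality]\label{fact:dual}
Let $\cA$ be the equations of a unit sphere or of a product of unit spheres, and let $\deg g\le t$. Then $\cA\vdash_t c\pm g\ge0$ for some constant $c$. If $\pE g\ge0$ for all degree-$t$ pseudo-distributions satisfying $\cA$, then $\cA\vdash_t g+\eps\ge0$ for all $\eps>0$.
\end{fact}

\begin{proof}
For monomials $f,f'$ of degree at most $t/2$, SoS proves $\pm ff'\le(f^2+f'^2)/2\le1$. So $1$ is an interior point of the cone of provably nonnegative polynomials. If $g+\eps$ were outside this cone, a separating functional could be normalized to a pseudo-distribution with $\pE g\le-\eps$.
\end{proof}

\subsection{Reweighting}

A \emph{partition of unity of degree $2r$} is a finite family $(q_y)$ of sums of squares of degree at most $2r$ with $\sum_yq_y=1$ on the sphere. To \emph{reweight} a degree-$t$ pseudo-distribution by it, draw $y$ with probability $\pE q_y$ and set $\pE_yg=\pE[q_yg]/\pE q_y$. The result is a pseudo-distribution of degree $t-2r$ on the sphere. If $\pE q_y=0$, then $\pE[q_yg]=0$ by Fact~\ref{fact:dual}. Hence
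\begin{equation}\label{eq:martingale}
\E_y\,\pE_y\,g=\pE g\qquad\text{whenever }\deg g\le t-2r .
\end{equation}

\subsection{Comparison with the Gaussian}

We write $X\cx X'$ if $\E\phi(X)\le\E\phi(X')$ for all convex $\phi:\R^d\to\R$. Call $X$ \emph{dominated} if $\E\phi(X)\le\E\phi(G)$ for all \emph{even} convex $\phi$. Equivalently, $\pm X\cx G$, where the sign is uniform and independent of $X$. We use three known results. The first strengthens Talagrand's comparison theorem.

\begin{fact}[{\cite[Theorem 1.1]{vH25}}, applied to $\pm X$]\label{fact:vh}
There is a universal $C_0\ge1$ such that $X/(C_0K)$ is dominated whenever $X$ is $K$-subgaussian.
\end{fact}

\begin{fact}[{\cite[Proposition 3.3]{HST26}}]\label{fact:hst}
Let $X$ be finitely supported with $X\cx cG$ for some $c\in(0,1)$. There is a coupling of $X$ and $G$ such that $\E[G\mid X]=X$ and the law of $G$ given any value of $X$ has a smooth, positive, log-concave density with respect to $\mathcal N(0,I_d)$.
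\end{fact}

\begin{fact}[\cite{Caf00}]\label{fact:caf}
A probability measure that has a log-concave density with respect to $\mathcal N(0,I_d)$ is the image of $\mathcal N(0,I_d)$ under a $1$-Lipschitz map.
\end{fact}

\section{The Anti-Concentration Program}\label{sec:program}

Fix $K,\delta>0$, $\gamma\in(0,K]$ and $\eps\in(0,1/2]$. Set $\sigma=C_0K$, $\eps_0=\eps/6$, and
\begin{equation}\label{eq:params}
b=\Big\lceil\log_2\frac2{\eps_0}\Big\rceil,\qquad W=\frac{8b\sigma}{\gamma},\qquad k=2\lceil6W^2\rceil,\qquad r=\Big\lceil\Big(\frac{16W^k}{\eps_0}\Big)^2\Big\rceil,\qquad t=8kr^2 .
\end{equation}
Thus $W=O\big(\frac K\gamma\log\frac1\eps\big)$ and $t=\exp(O(W^2\log W))$. Call $x_1,\dots,x_n$ a \emph{good sample} for $X$ if
\[
\Big\|\frac1n\sum_ix_i^{\otimes j}-\E X^{\otimes j}\Big\|_F\le\sigma^j\eps_0e^{-W}\qquad\text{for all even }j\le k .
\]
Both goodness and $K$-subgaussianity are preserved by linear maps of norm at most $1$.

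\begin{theorem}[Certifying anti-concentration]\label{thm:main}
Let $X$ be $K$-subgaussian. There is $n_0=(dW)^{O(W^2)}$ such that $n\ge n_0$ i.i.d.\ samples of $X$ are good with probability at least $1-n^{-1/2}$. Every good sample has the following two properties.
\begin{enumerate}
\item[(a)] $\cA_\delta\vdash_t\frac1n\sum_iw_i\le\beta_X(\delta+\gamma)+\eps$.
\item[(b)] Let $\pE$ be a degree-$t$ pseudo-distribution satisfying $\cA_\delta$, and let $u$ be the output of Theorem~\ref{thm:round} on its restriction to $v$. Then
\[
\E_u\Pr_X\big[|\ip{X,u}|\le\delta+\gamma\big]\ \ge\ \pE\,\frac1n\sum_iw_i-\eps .
\]
\end{enumerate}
\end{theorem}

The proof uses two statements. The first is proved in Section~\ref{sec:reweight}.

\begin{theorem}[Oblivious rounding]\label{thm:round}
Let $k\ge2$ be even and let $r\ge1$ be an integer. There is a randomized algorithm that takes a pseudo-distribution $\pE$ of degree $t=8kr^2$ on the sphere, runs in time $d^{O(t)}$, and outputs a unit vector $u$ with the following properties.
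\begin{enumerate}
\item[(i)] For every dominated $X$ and every even $j\le k$,
\[
\big|\E_u\E_X\ip{X,u}^j-\pE\,\E_X\ip{X,v}^j\big|\le8\,j!/\sqrt r .
\]
\item[(ii)] For every symmetric matrix $N$ with $\|N\|\le1$ and every $c\in\R$,
\[
\E_u(u^\top Nu-c)^2\le\pE(v^\top Nv-c)^2+4/r .
\]
\end{enumerate}
\end{theorem}

\begin{lemma}[A polynomial above the slab]\label{lem:box}
Suppose $\sigma=1$. There is an even polynomial $p$ of degree $k$ such that $p\ge0$ on $\R$, $p\ge1$ on $[-\delta,\delta]$, and $|p^{(j)}(0)|\le W^j$ for $1\le j\le k$. Moreover, for every dominated $X$ and every unit vector $u$,
\[
\E\,p(\ip{X,u})\le\Pr\big[|\ip{X,u}|\le\delta+\gamma\big]+3\eps_0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Divide $X$, the samples, $\delta$ and $\gamma$ by $\sigma$. By Fact~\ref{fact:vh}, we may then assume that $\sigma=1$ and that $X$ is dominated. For $j\le k$, the expected squared Frobenius error of the $j$th empirical moment is at most $\E|X|^{2j}/n\le\E|G|^{2j}/n\le(kd)^k/n$. So the sample fails to be good with probability at most $k(kd)^ke^{2W}/(\eps_0^2n)$. This proves the first claim.

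Let $\pE$ be any degree-$t$ pseudo-distribution on the sphere, and expand $p$ in monomials. On a good sample,
\[
\pE\,\frac1n\sum_ip(\ip{x_i,v})-\pE\,\E_Xp(\ip{X,v})\le\sum_{j\le k}\frac{W^j}{j!}\,\eps_0e^{-W}\le\eps_0 .
\]
By Theorem~\ref{thm:round}(i),
\[
\pE\,\E_Xp(\ip{X,v})-\E_u\E_Xp(\ip{X,u})\le\sum_{j\le k}\frac{8W^j}{\sqrt r}\le\frac{16W^k}{\sqrt r}\le\eps_0 .
\]
Together with Lemma~\ref{lem:box}, these give
\begin{equation}\label{eq:key}
\pE\,\frac1n\sum_ip(\ip{x_i,v})\le\E_u\Pr_X\big[|\ip{X,u}|\le\delta+\gamma\big]+5\eps_0 .
\end{equation}

The nonnegative univariate polynomial $p$ is a sum of squares. By the Markov--Luk\'acs theorem, $p(z)-1=s_0(z)+s_1(z)(\delta^2-z^2)$ for sums of squares $s_0,s_1$ of degrees at most $k$ and $k-2$. Modulo $w^2-w$,
\[
p(z)-w=(1-w)^2p(z)+w^2s_0(z)+s_1(z)\,w(\delta^2-z^2).
\]
Hence $\cA_\delta\vdash_{k+2}w_i\le p(\ip{x_i,v})$, and (b) follows from~\eqref{eq:key}.

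The right side of~\eqref{eq:key} is at most $\beta_X(\delta+\gamma)+5\eps_0$. By Fact~\ref{fact:dual},
\[
\{|v|^2=1\}\ \vdash_t\ \frac1n\sum_ip(\ip{x_i,v})\le\beta_X(\delta+\gamma)+\eps ,
\]
and (a) follows.
\end{proof}

\subsection{The slab polynomial}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
Let $\kappa(z)$ be the probability density proportional to $(\sin x/x)^{2b}$, where $x=4z/\gamma$. Its Fourier transform is supported in $[-W,W]$. The integral of $(\sin x/x)^{2b}$ is at least $2\cdot2^{-b}$ over $|x|\le1$ and at most $4\cdot4^{-b}$ over $|x|\ge2$. So $\kappa$ has mass at most $2^{1-b}\le\eps_0$ outside $[-\gamma/2,\gamma/2]$.

Let $f$ be the convolution of $\kappa$ with the indicator of $[-\delta-\gamma/2,\delta+\gamma/2]$. Then $f$ is even and takes values in $[0,1]$. It is at least $1-\eps_0$ when $|z|\le\delta$ and at most $\eps_0$ when $|z|>\delta+\gamma$. Bernstein's inequality for band-limited functions gives $|f^{(j)}|\le W^j$. Define
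\[
p(z)=\eps_0+\sum_{j<k}\frac{f^{(j)}(0)}{j!}z^j+\frac{(Wz)^k}{k!}.
\]
By Taylor's theorem, $f+\eps_0\le p\le f+\eps_0+2(Wz)^k/k!$. Finally, for dominated $X$,
\[
\frac{\E(W\ip{X,u})^k}{k!}\le\frac{W^k(k-1)!!}{k!}=\frac{W^k}{2^{k/2}(k/2)!}\le\Big(\frac{eW^2}k\Big)^{k/2}\le2^{-k}\le\frac{\eps_0}2 .\qedhere
\]
\end{proof}

\subsection{Slabs away from the origin}

Let $\beta^*_X(\delta)=\sup\Pr[|\ip{X,u}-c|\le\delta]$, over unit vectors $u$ and $c\in\R$. For $B>0$, let $\cA_{\delta,B}$ be obtained from $\cA_\delta$ by adding two variables with $a^2+a'^2=1$ and replacing $\ip{x_i,v}$ by $\ip{x_i,v}-Ba$. This system ranges over all slabs centered in $[-B,B]$.

\begin{corollary}
Let $X$ be $K$-subgaussian. There is $t=t(K,B,\delta,\gamma,\eps)$ such that, with high probability over $n\ge d^t$ samples, $\cA_{\delta,B}\vdash_t\frac1n\sum_iw_i\le\beta_X^*(\delta+2\gamma)+2\eps$.
\end{corollary}

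\begin{proof}
Apply~\eqref{eq:key} to the $O(K+B)$-subgaussian vector $\sqrt2(X,-B,0)$ and the unit vector $(v,a,a')/\sqrt2$. Let $u'$ consist of the first $d$ coordinates of $u$. Theorem~\ref{thm:round}(ii) gives $\E(2|u'|^2-1)^2\le16/r$. After increasing $r$ if necessary, $\sqrt2|u'|\ge(\delta+\gamma)/(\delta+2\gamma)$ with probability at least $1-\eps$. On this event the probability in~\eqref{eq:key} is at most $\beta_X^*(\delta+2\gamma)$. Conclude by duality on the product of the two spheres.
\end{proof}

\section{Moments of Subgaussian Distributions}\label{sec:structure}

We need two simple properties of a dominated vector $Y$. First, $\xi Y$ is dominated for every random variable $\xi\in[0,1]$, even one that depends on $Y$. This holds because even convex functions are nondecreasing along rays from the origin. Second, every pseudo-distribution of degree at least $2i$ on the sphere satisfies
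\begin{equation}\label{eq:moment}
\pE\,\E_Y\ip{Y,v}^{2i}\le\pE\,\E_G\ip{G,v}^{2i}=(2i-1)!!\le(i!)^2 .
\end{equation}
Indeed, $x\mapsto\pE\ip{x,v}^{2i}$ is even and has a positive semidefinite Hessian. This is essentially the theorem of~\cite{DHPT25}.

The next lemma describes the moments exactly. The martingale in its proof is the one used in~\cite{HST26} to write $X$ as a sum of three Gaussians.

\begin{lemma}[Splitting off a quadratic form]\label{lem:structure}
Let $X$ be dominated. There is a random pair $(N,Y)$, where $N$ is a symmetric matrix with $0\preceq N\preceq I$ and $Y$ is dominated, such that for all $v\in\R^d$ and all even $j\ge2$,
\begin{equation}\label{eq:ito}
\E\ip{X,v}^j=(j-1)!!\,|v|^j-\binom j2\E\big[(v^\top Nv)\ip{Y,v}^{j-2}\big].
\end{equation}
\end{lemma}

\begin{proof}
A random sign does not change even moments, so assume $X\cx G$.

Suppose first that Fact~\ref{fact:hst} applies to $X$. For each value $x$ of $X$, Fact~\ref{fact:caf} gives a $1$-Lipschitz map $T_x$ that sends $\mathcal N(0,I_d)$ to the law of $G$ given $X=x$. Let $(B_s)_{s\in[0,1]}$ be a Brownian motion independent of $X$, let $P_s$ be the heat semigroup, and put
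\[
Z_s=\E\big[T_X(B_1)\,\big|\,X,(B_{s'})_{s'\le s}\big]=(P_{1-s}T_X)(B_s).
\]
Then $Z_0=X$ and $Z_1\sim\mathcal N(0,I_d)$, and every $Z_s$ is dominated by Jensen's inequality. Also $dZ_s=\Gamma_s\,dB_s$, where $\Gamma_s$ is the Jacobian of the $1$-Lipschitz map $P_{1-s}T_X$ at $B_s$. In particular $\|\Gamma_s\|\le1$. All moments of $Z_s$ are bounded, so It\^o's formula gives
\[
\E\ip{Z_1,v}^j-\E\ip{Z_0,v}^j=\binom j2\int_0^1\E\big[(v^\top\Gamma_s\Gamma_s^\top v)\ip{Z_s,v}^{j-2}\big]\,ds .
\]
Take $N=\Gamma_s\Gamma_s^\top$ and $Y=Z_s$ at an independent uniform time $s\in[0,1]$.

In general, let $\mathcal F_m$ be finite $\sigma$-algebras that increase to the one generated by $X$. The first case applies to $X_m=(1-1/m)\E[X\mid\mathcal F_m]$, and $X_m\to X$ in every $L^p$ with $p<\infty$. The resulting pairs $(N_m,Y_m)$ have uniformly bounded moments of each order. So a subsequence converges in law, with all moments, to a pair $(N,Y)$ satisfying~\eqref{eq:ito}. Even convex functions are continuous and bounded below, so $Y$ is dominated by Fatou's lemma.
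\end{proof}

\section{Reweighting over the Sphere in Dimension-Free Degree}\label{sec:reweight}

The algorithm of Theorem~\ref{thm:round} has two steps.
\begin{enumerate}
\item Reweight $k/2$ times. Each time, use the partition of unity that Theorem~\ref{thm:pin} gives for the current pseudo-distribution.
\item Output the vector that Lemma~\ref{lem:extract} gives for the resulting pseudo-distribution.
\end{enumerate}
Call a random symmetric $d\times d$ matrix $N$ \emph{admissible} if $\E N^2\preceq I$. In the next two statements, $N$ is independent of the random choices of the procedure.

\begin{theorem}[Pinning all quadratic forms]\label{thm:pin}
Let $\pE$ be a pseudo-distribution of degree at least $6r$ on the sphere. There is a partition of unity $(q_y)$ of degree $2r$ such that, for every admissible $N$,
\[
\E_N\,\E_y\,\pE_y\big(v^\top Nv-\pE_y[v^\top Nv]\big)^2\le\frac{10}r .
\]
One can sample $y$ and compute $q_y$ in time $d^{O(r)}$.
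\end{theorem}

\begin{lemma}[Extracting a vector]\label{lem:extract}
Let $\pE$ be a pseudo-distribution of degree at least $2r^2+4$ on the sphere. In time $d^{O(r^2)}$ one can sample a unit vector $u$ such that $\E uu^\top=\pE vv^\top$ and, for every random pair $(N,c)$ with $N$ admissible and $c\in\R$,
\begin{equation}\label{eq:extract}
\E_{N,c}\,\E_u(u^\top Nu-c)^2\le\E_{N,c}\,\pE(v^\top Nv-c)^2+4/r .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
During Step 1 the degree stays at least $7kr^2\ge\max\{6r,\,2r^2+4,\,2k\}$, which suffices for everything below. By~\eqref{eq:martingale}, both conclusions of Lemma~\ref{lem:extract} remain true when reweightings precede it. This proves (ii).

Put $\eta=\sqrt{14/r}$, so that $2\eta\le8/\sqrt r$. We prove the following by induction on even $j$. If at least $j/2$ reweightings remain, then for every dominated $X$ the error in (i), measured against the current pseudo-distribution, is at most $2\eta\,j!$. For $j=0$ and $j=2$ the error is zero.

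Let $j\ge4$. Take $(N,Y)$ from Lemma~\ref{lem:structure}, independent of the algorithm, and put
\[
F(v)=\E_{N,Y}\big[(v^\top Nv)\ip{Y,v}^{j-2}\big].
\]
By~\eqref{eq:ito}, the error equals $\binom j2|\E_uF(u)-\pE F|$. Let $y$ be the outcome of the next reweighting. Define
\[
h=h(y,N)=\pE_y[v^\top Nv]\in[0,1],\qquad F_y(v)=\E_{N,Y}\big[h\,\ip{Y,v}^{j-2}\big].
\]
Theorem~\ref{thm:pin} gives $\E_{y,N}\pE_y(v^\top Nv-h)^2\le10/r$. Applying~\eqref{eq:extract} conditionally on $y$, with $c=h$, gives $\E_{y,N,u}(u^\top Nu-h)^2\le14/r$. By Cauchy--Schwarz and~\eqref{eq:moment},
\[
\big|\pE F-\E_y\pE_yF_y\big|\le\eta\,(j-2)!\qquad\text{and}\qquad\big|\E_uF(u)-\E_{y,u}F_y(u)\big|\le\eta\,(j-2)!\,.
\]
For fixed $y$, the form $F_y$ is the moment of order $j-2$ of the dominated vector $h^{1/(j-2)}Y$. The induction hypothesis, applied to $\pE_y$, gives
\[
\big|\E[F_y(u)\mid y]-\pE_yF_y\big|\le2\eta\,(j-2)!\,.
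\]
The total error is at most $\binom j2\cdot4\eta\,(j-2)!=2\eta\,j!$.
\end{proof}

\subsection{Pinning all quadratic forms}

\begin{proof}[Proof of Theorem~\ref{thm:pin}]
Let $\pF$ be the average of $\pE$ and the uniform distribution on the sphere. Then $\pE s\le2\pF s$ for every sum of squares $s$.

Let $V\subseteq(\R^d)^{\otimes r}$ be the space of symmetric tensors, let $D=\dim V\le d^r$, and let $\psi=v^{\otimes r}\in V$. For a symmetric operator $A$ on $V$, write $p_A(v)=\ip{\psi,A\psi}$. Then $p_I=1$, and $p_A$ is a sum of squares if $A\succeq0$. A \emph{measurement} is a finite family of operators $\Pi_y\succeq0$ on $V$ with $\sum_y\Pi_y=I$. Each measurement gives a partition of unity $q_y=p_{\Pi_y}$ of degree $2r$.

\medskip\noindent\emph{Step 1: a map that reduces degree.}
Let $M=\pF[\psi\psi^\top]$. For $T\in V$, projecting onto Hermite polynomials of degree $r$ shows that $\E\ip{T,G^{\otimes r}}^2\ge r!\,\|T\|_F^2$. Also $\E|G|^{2r}=d(d+2)\cdots(d+2r-2)\le r!\,d^r$. Hence $M\succeq\frac12d^{-r}I$.

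Give the symmetric operators on $V$ the inner product $\ip{A,B}_M=\tr(AM^{1/2}BM^{1/2})$. In an eigenbasis of $M$, we have $\|A\|_M^2=\sum_{a,b}\sqrt{M_{aa}M_{bb}}\,A_{ab}^2$. By the AM--GM inequality,
\begin{equation}\label{eq:norms}
\tfrac12d^{-r}\|A\|_F^2\le\|A\|_M^2\le\tr(A^2M)=\pF p_{A^2}.
\end{equation}
For a polynomial $g$ of degree at most $4r$, define
\[
\Lambda(g)=M^{-1/2}\,\pF[g\,\psi\psi^\top]\,M^{-1/2}.
\]
Then $\Lambda(1)=I$, and $\Lambda(g)\succeq0$ if $g$ is a sum of squares. Moreover,
\begin{equation}\label{eq:adjoint}
\ip{A,\Lambda(g)}_M=\pF[p_A\,g]\qquad\text{and}\qquad\pF\,p_{\Lambda(g)}=\pF g .
\end{equation}
The first identity is immediate from the definitions, and the second is its case $A=I$.

Let $\Phi(A)=\Lambda(p_A)$. Since $\ip{A,\Phi(B)}_M=\pF[p_Ap_B]$, the map $\Phi$ is self-adjoint with nonnegative eigenvalues. It preserves the semidefinite order and fixes $I$, so $\|\Phi(A)\|\le\|A\|$. Thus $\Phi$ has an eigenbasis $(A_i)$, orthonormal for $\ip{\cdot,\cdot}_M$, with eigenvalues $\lambda_i\in[0,1]$. In this basis
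\begin{equation}\label{eq:orth}
\pF[p_{A_i}p_{A_j}]=\lambda_i\mathbf 1_{i=j}.
\end{equation}
Let $J=\{i:\lambda_i\ge4/5\}$.

\medskip\noindent\emph{Step 2: a tree of measurements.}
We construct a sequence of measurements. Each comes with real numbers $e_i(y)$, for $i\in J$, such that
\begin{equation}\label{eq:unbiased}
\sum_ye_i(y)\,\Pi_y=A_i,\qquad\text{and hence}\qquad\sum_ye_i(y)\,q_y=p_{A_i}.
\end{equation}
At level $0$, fix an orthonormal basis $f_1,\dots,f_D$ of $V$. For $y=(a,b,\pm)$ with $a,b\in[D]$, put
\[
\Pi_y=\frac1{4D}(f_a\pm f_b)(f_a\pm f_b)^\top,\qquad e_i(y)=\pm D\,\ip{f_a,A_if_b}.
\]
This is a measurement satisfying~\eqref{eq:unbiased}, and $|e_i(y)|\le d^{O(r)}$ by~\eqref{eq:norms}.

Given one level, the next has pairs $(y,z)$ as outcomes, with
\[
\Pi'_{y,z}=\Lambda(q_yq_z),\qquad e_i'(y,z)=\frac{e_i(y)+e_i(z)}{2\lambda_i}.
\]
These operators are positive semidefinite and sum to $\Lambda(1)=I$. They satisfy~\eqref{eq:unbiased} because
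\[
\sum_{y,z}e_i'(y,z)\,\Pi'_{y,z}=\frac{\Lambda(p_{A_i})}{\lambda_i}=A_i .
\]

Consider the matrix $S_{ij}=\sum_y\pF[q_y]\,e_i(y)e_j(y)$, indexed by $J$. By~\eqref{eq:adjoint}, the outcome $(y,z)$ has probability $\pF[q_yq_z]$ under $\pF$. Using~\eqref{eq:unbiased} and~\eqref{eq:orth}, the matrix at the next level is
\[
S'_{ij}=\frac1{4\lambda_i\lambda_j}\sum_{y,z}\pF[q_yq_z]\big(e_i(y)+e_i(z)\big)\big(e_j(y)+e_j(z)\big)=\frac{S_{ij}+\lambda_i\mathbf 1_{i=j}}{2\lambda_i\lambda_j}.
\]
Since $2\lambda_i\lambda_j\ge32/25$, this recursion contracts the Frobenius distance by a factor $25/32$. Its fixed point is the diagonal matrix with entries $S^*_{ii}=\lambda_i/(2\lambda_i^2-1)$. At level $0$ we have $\|S-S^*\|_F\le d^{O(r)}$. So at a level $L=O(r\log d)$, which depends only on $r$ and $d$,
\[
\|S-S^*\|_F\le1/r .
\]
We use the measurement at level $L$.

\medskip\noindent\emph{Step 3: the variance after reweighting.}
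Let $A=\sum_i\alpha_iA_i$ be any symmetric operator on $V$. For $i\in J$ put $\theta_i=(2\lambda_i^2-1)\alpha_i$, and let $c(y)=\sum_{i\in J}\theta_ie_i(y)$. Note that $|\theta|\le|\alpha|=\|A\|_M$. Expanding the square and using~\eqref{eq:unbiased} and~\eqref{eq:orth},
\begin{align*}
\sum_y\pF\big[q_y\,(p_A-c(y))^2\big]
&=\sum_i\lambda_i\alpha_i^2-2\sum_{i\in J}\lambda_i\alpha_i\theta_i+\theta^\top S\theta\\
&\le\sum_{i\notin J}\lambda_i\alpha_i^2+\sum_{i\in J}2\lambda_i(1-\lambda_i^2)\alpha_i^2+\frac{|\alpha|^2}r\\
&\le4\sum_i(1-\lambda_i)\alpha_i^2+\frac{|\alpha|^2}r\\
&\le4\,\pF\big[p_{A^2}-p_A^2\big]+\frac1r\,\pF p_{A^2}.
\end{align*}
The third line uses $\lambda\le4(1-\lambda)$ for $\lambda<4/5$ and $2\lambda(1+\lambda)\le4$ for $\lambda\le1$. The last line uses~\eqref{eq:norms} and $\pF p_A^2=\sum_i\lambda_i\alpha_i^2$.

Now let $N$ be a symmetric $d\times d$ matrix. Let $A=\frac1r\sum_{l=1}^rN^{(l)}$, where $N^{(l)}$ acts as $N$ on the $l$th tensor factor. This operator preserves $V$, and on the sphere
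\[
p_A=v^\top Nv,\qquad p_{A^2}=\frac1r\,v^\top N^2v+\Big(1-\frac1r\Big)(v^\top Nv)^2 .
\]
Also $v^\top N^2v-(v^\top Nv)^2=|Nv-(v^\top Nv)v|^2$ is a sum of squares. The bound above is therefore at most $\frac5r\pF[v^\top N^2v]$. The pseudo-mean minimizes the squared error, so
\[
\E_y\pE_y\big(p_A-\pE_yp_A\big)^2\le\sum_y\pE\big[q_y\,(p_A-c(y))^2\big]\le\frac{10}r\,\pF[v^\top N^2v].
\]
The measurement does not depend on $N$. Averaging over an admissible $N$ gives the stated bound.

\medskip\noindent\emph{Step 4: sampling.}
We describe a recursive procedure. Given a level and an operator $\rho\succeq0$ of trace $1$, it draws an outcome $y$ of that level with probability $\tr(\rho\Pi_y)$ and returns $\Pi_y$. At level $0$ there are only $2D^2$ outcomes. At a higher level, let $s=p_{M^{-1/2}\rho M^{-1/2}}$. This is a sum of squares with $\pF s=1$, and
\[
\tr(\rho\,\Pi'_{y,z})=\pF[s\,q_yq_z].
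\]
Draw $y$ by a recursive call with the operator $\pF[s\,\psi\psi^\top]$. Then draw $z$ by a recursive call with $\pF[s\,q_y\psi\psi^\top]/\pF[s\,q_y]$, and return $\Lambda(q_yq_z)$. We start at level $L$ with $\rho=\pE[\psi\psi^\top]$. There are $O(2^L)=d^{O(r)}$ calls, and each takes time $d^{O(r)}$.
\end{proof}

\subsection{Extracting a vector}

The first half of the next proof is a discrete form of Eldan's stochastic localization~\cite{Eld20}.

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Let $\mu=\pE v$ and $\Sigma=\pE vv^\top-\mu\mu^\top$, and let $e$ be a top unit eigenvector of $\Sigma$. Reweight by
\[
q_\pm=\tfrac14|v\pm e|^2=\tfrac12\big(1\pm\ip{e,v}\big).
\]
With probability $\pi_\pm=\pE q_\pm$, the mean moves by $\pm\Sigma e/(2\pi_\pm)$. Since $1/\pi_++1/\pi_-\ge4$, the expected squared move is at least $\|\Sigma\|^2$. (If one of $\pi_\pm$ vanishes, then $\Sigma=0$.) When this step is repeated, the means form a martingale in the unit ball. Hence the successive covariances satisfy $\sum_{l<r^2}\E\|\Sigma_l\|^2\le1$. We stop after a uniformly random number $T\in\{0,\dots,r^2-1\}$ of steps, so that $\E\|\Sigma_T\|\le1/r$.

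Let $R=\pE_T[vv^\top]$ have eigenvalues $\theta_1\ge\theta_2\ge\cdots$ and orthonormal eigenvectors $f_i$. Then $\tr R=1$. Since $R-\Sigma_T$ has rank at most one, $\theta_2\le\|\Sigma_T\|$. Output $u=\sum_i\pm\sqrt{\theta_i}f_i$ with independent uniform signs. This is a unit vector, and the mean of $uu^\top$ over the signs is $R$. The variance of $u^\top Nu$ over the signs is
\[
4\sum_{i<j}\theta_i\theta_j\ip{f_i,Nf_j}^2\le4\theta_2\tr(RN^2).
\]
Its average over $N$ and over the reweightings is at most $4/r$. The squared bias is $(\pE_T[v^\top Nv]-c)^2\le\pE_T(v^\top Nv-c)^2$. Both claims now follow from~\eqref{eq:martingale}.
\end{proof}

\section{Clustering Mixtures of Subgaussian Distributions}\label{sec:cluster}

\begin{definition}
For $K\ge1$, a distribution is \emph{$K$-regular} if it is an invertible affine image of a $K$-subgaussian vector $X$ with mean $0$, covariance $I$, and $\beta_X^*(\delta)\le K\delta$ for all $\delta>0$. Two distributions with means $\mu_a,\mu_b$ and covariances $\Sigma_a,\Sigma_b$ are \emph{$\Delta$-separated} if, possibly after exchanging $a$ and $b$, some $v\ne0$ satisfies
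\[
v^\top\Sigma_bv+\ip{\mu_a-\mu_b,v}^2\ge\Delta^2\,v^\top\Sigma_av .
\]
\end{definition}

This covers mean separation and spectral separation. Gaussians can also be clustered when their covariances are far apart in Frobenius norm, but regular distributions cannot. For example, $\mathcal N(0,I)$ and $\frac12\mathcal N(0,I)+\frac12\mathcal N(0,2I)$ share half of their mass.

\begin{theorem}[Robust clustering]\label{thm:cluster}
For all $m,K,\eps$ there are $\Delta,\theta,C>0$ and an algorithm with the following guarantee. Draw $n\ge d^C$ samples from the uniform mixture of $m$ distributions that are $K$-regular and pairwise $\Delta$-separated, and let an adversary replace $\theta n$ of them. In time $n^C$ and with probability at least $0.9$, the algorithm outputs a partition that agrees with the true one on all but $\eps n$ points.
\end{theorem}

As in~\cite{BK20,BKRTV24}, we split the data recursively. We need one known estimator.

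\begin{fact}[Robust covariance estimation, \cite{KSS18} with \cite{DHPT25}]\label{fact:cov}
For every $K$ there are $c>0$ and a polynomial-time algorithm with the following guarantee. Let $Z$ be centered with covariance $H\succ0$, and suppose that $H^{-1/2}Z$ is $K$-subgaussian. Given polynomially many samples, at most a $c$ fraction of which are adversarially replaced, the algorithm with high probability outputs $\widehat H$ with $H/2\preceq\widehat H\preceq2H$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
We choose $\theta$ small in terms of $m,K,\eps$, then $\kappa$ small, then $\Delta$ large, and finally $C$.

Replace each point $x$ by $z=\pm(x,1)$, with independent uniform signs. Let $Z_a$ denote component $a$ after this change, and put $s_a(g)=(\E\ip{Z_a,g}^2)^{1/2}$ for $g\in\R^{d+1}$. If $v$ witnesses the separation of $a$ and $b$, then $g=(v,-\ip{\mu_a,v})$ has $s_b(g)\ge\Delta s_a(g)$. For small enough $\kappa=\kappa(\theta,K)$ and all $g\ne0$,
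\begin{equation}\label{eq:scale}
\Pr\big[\kappa s_a(g)<|\ip{Z_a,g}|<s_a(g)/\kappa\big]\ge1-\theta .
\end{equation}
To see this, scale so that $s_a(g)=1$. The upper bound fails with probability at most $\kappa^2$. If the affine function $\ip{(x,1),g}$ has variance at least $\kappa$, the lower bound fails with probability at most $K\sqrt\kappa$. Otherwise its mean is at least $\sqrt{1-\kappa}$ in absolute value, and by Chebyshev's inequality the lower bound fails with probability $O(\kappa)$.

For nonempty $S\subseteq[m]$, let $Z_S$ be the uniform mixture of the components in $S$, and let $H_S$ be its covariance. For $a\in S$ we have $s_a(g)^2\le m\,g^\top H_Sg$. So $\sqrt2H_S^{-1/2}Z_S$ is $O(K\sqrt m)$-subgaussian. With high probability the uncorrupted sample has the following properties.
\begin{itemize}
\item Each component has $(1/m\pm\theta)n$ points.
\item Within each component, the frequency of every set $\{|\ip{z,g}|\le\tau\}$ is within $\theta$ of its probability. This is the VC inequality.
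\item For every $S$, the points from $S$, multiplied by $\sqrt2H_S^{-1/2}$, form a good sample for the parameters used below.
\end{itemize}

\emph{One split.} Suppose we hold a set $P$ whose symmetric difference with the uncorrupted points from some $S$ has size at most $\zeta n$, where $\zeta\le2m\theta$. The size of $P$ reveals $|S|$. Assume $|S|\ge2$. After trimming to a fixed size, $P$ is an $O(m^2\theta)$-corrupted sample of $Z_S$, so Fact~\ref{fact:cov} applies. Change coordinates so that $\widehat H=I$. Now $I/2\preceq H_S\preceq2I$. The uncorrupted points from $S$ are the image of a good sample under a map of norm at most $1$, so they are a good sample for $Z_S$.

By separation, there are a unit vector $g$ and a component $a\in S$ with $s_a(g)\le\sqrt{2m}/\Delta$. Put $\rho=\sqrt{2m}/(\kappa\Delta)$. By~\eqref{eq:scale}, at least $n/(2m)$ points of $P$ satisfy $|\ip{z,g}|\le\rho$. So we can compute a pseudo-distribution that satisfies $\cA_\rho$ on $P$ and has $\pE\sum_iw_i\ge n/(2m)$. Round it to a unit vector $u$.

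For the analysis, drop the points of $P$ that are not uncorrupted points from $S$, and set $w_i=0$ on the missing ones. This does not change the pseudo-distribution of $v$, and the objective on the good sample is at least $1/(3m)$. Theorem~\ref{thm:main}(b), with $\gamma=\rho$ and error $1/(12m)$, gives
\[
\E_u\Pr\big[|\ip{Z_S,u}|\le2\rho\big]\ge\frac1{4m}.
\]
So with probability at least $1/(8m)$, this slab has mass at least $1/(8m)$. Round $O(m\log m)$ times and keep the $u$ whose slab contains the most points of $P$. With probability at least $1-1/(100m)$, its slab has mass greater than $\theta$. By~\eqref{eq:scale}, some $a\in S$ then has $s_a(u)<2\rho/\kappa$. Since $H_S\succeq I/2$, some $b\in S$ has $s_b(u)\ge1/2$.

Choose $\tau\in[2\rho/\kappa^2,\ \kappa/2]$ with $\log\tau$ uniform. Each interval $(\kappa s_c(u),s_c(u)/\kappa)$, for $c\in S$, has logarithmic length $2\log(1/\kappa)$. For large $\Delta$, the threshold $\tau$ misses all of them with probability at least $1-1/(100m)$. Split $P$ according to whether $|\ip{z,u}|\le\tau$. Each component has all but a $2\theta$ fraction of its points on one side, and $a$ and $b$ lie on opposite sides. So both parts satisfy our assumption, with $\zeta+2\theta$ in place of $\zeta$.

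We start from $S=[m]$ and $\zeta=2\theta$, and finish after $m-1$ splits. At most $2m^2\theta n\le\eps n$ points are misplaced.
\end{proof}

\section{List-Decodable Regression}\label{sec:regression}

\begin{model}\label{model}
Let $\ell^*\in\R^d$ with $|\ell^*|\le1$, and let $\nu>0$. The input consists of $n$ pairs $(x_i,y_i)$. On an unknown set $\mathcal I$ of $\alpha n$ indices, the $x_i$ are i.i.d.\ samples of $X$ and $|y_i-\ip{x_i,\ell^*}|\le\nu$. The noise and all other pairs are chosen by an adversary who sees these samples.
\end{model}

Noiseless data fits the model for every $\nu>0$, and $\nu$ then serves as an accuracy parameter.

\begin{theorem}[List-decodable regression]\label{thm:regression}
Let $X$ be $K$-subgaussian with $\beta_X(\delta)\le\alpha-\tau$, where $\delta,\tau>0$, and let $\nu\le K$. There is $W=O\big(\frac K\nu\log\frac2\tau\big)$ and an algorithm for Model~\ref{model} with the following guarantee. If $\alpha n\ge(dW)^{O(W^2)}$, it runs in time $n^{\exp(O(W^2\log W))}$ and outputs $O(1/\tau)$ vectors. With probability at least $0.99$, one of them is within distance $5\nu/\delta$ of $\ell^*$.
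\end{theorem}

\begin{proof}
The vector $\bar X=(X,-\ip{X,\ell^*},0)\in\R^{d+2}$ is $\sqrt2K$-subgaussian. Take the parameters~\eqref{eq:params} for $\bar X$, with $\gamma=\nu$ and $\eps=\tau/4$. With high probability the corresponding points $(\bar x_i)_{i\in\mathcal I}$ are a good sample.

Write $v=(v',v_0,v_1)\in\R^d\times\R\times\R$ and consider the system
\[
|v|^2=1,\qquad v_0^2=\tfrac12,\qquad w_i^2=w_i,\qquad\sum_iw_i=\alpha n,\qquad w_i\big(\ip{x_i,v'}-y_iv_0\big)^2\le\tfrac12w_i\nu^2 .
\]
It is satisfied by $w=\mathbf 1_{\mathcal I}$ and $v=(\ell^*,1,\sqrt{1-|\ell^*|^2})/\sqrt2$. Following~\cite{KKK19,RY20}, compute a pseudo-distribution of degree $t+2$ that satisfies the system and minimizes $|\pE w|^2$. First-order optimality in the direction of the true solution gives
\[
\sum_{i\in\mathcal I}\pE w_i=\ip{\pE w,\mathbf 1_{\mathcal I}}\ge|\pE w|^2\ge\alpha^2n=\alpha|\mathcal I| .
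\]

For $i\in\mathcal I$ we have $\ip{\bar x_i,v}=(\ip{x_i,v'}-y_iv_0)+\xi_iv_0$ with $|\xi_i|\le\nu$. Using $(a+b)^2\le2a^2+2b^2$, the system proves $w_i\ip{\bar x_i,v}^2\le2\nu^2w_i$ in degree $4$. So $\pE$ satisfies $\cA_{\sqrt2\nu}$ on the points $(\bar x_i)_{i\in\mathcal I}$ in degree $t$. The algorithm does not know these points, but the rounding does not use them. By Theorem~\ref{thm:main}(b), its output $u=(u',u_0,u_1)$ satisfies
\[
\E_u\Pr\big[|\ip{\bar X,u}|\le\tfrac52\nu\big]\ge\alpha-\tau/4 .
\]
Hence the inner probability exceeds $\alpha-\tau$ with probability at least $3\tau/4$ over $u$. By Theorem~\ref{thm:round}(ii), $\Pr[u_0^2<1/4]\le64/r\le\tau/4$.

Let $\hat\ell=u'/u_0$, so that $\ip{\bar X,u}=u_0\ip{X,\hat\ell-\ell^*}$. With probability at least $\tau/2$,
\[
\Pr_X\big[|\ip{X,\hat\ell-\ell^*}|\le5\nu\big]>\alpha-\tau\ge\beta_X(\delta).
\]
This forces $|\hat\ell-\ell^*|<5\nu/\delta$. Output the results of $O(1/\tau)$ independent roundings.
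\end{proof}

\section{Distributions with Heavier Tails}\label{sec:heavy}

The same rounding algorithm works for a second class of distributions. Call a symmetric tensor $T$ of order $j\ge1$, or its form $T(v)=\ip{T,v^{\otimes j}}$, \emph{flat} if its $d\times d^{j-1}$ flattening has operator norm at most $1$. A centered vector $X$ with all moments finite has \emph{$K$-flat cumulants} if for every $j$ its $j$th cumulant tensor $\kappa_j$ is $j!\,K^j$ times a flat tensor.

\begin{theorem}\label{thm:heavy}
Let $X$ have $K$-flat cumulants. There is $t=t(K,\delta,\gamma,\eps)$ such that conclusions (a) and (b) of Theorem~\ref{thm:main} hold with high probability for $n\ge d^t$ samples of $X$.
\end{theorem}

\begin{proof}
Let $F$ be a product of flat forms, of even total degree $j\le k$. We claim that the algorithm of Theorem~\ref{thm:round} satisfies $|\E_uF(u)-\pE F|\le j\eta$, where $\eta=\sqrt{14/r}$. We repeat the induction in the proof of that theorem.

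A product of two flat linear forms is flat, so we may write $F=TF'$ with $T$ flat of order $i\ge2$. Slicing $T$ gives
\[
T(v)=\sum_{\omega\in[d]^{i-2}}(v^\top N_\omega v)\,v_\omega,\qquad v_\omega=v_{\omega_1}\cdots v_{\omega_{i-2}} ,
\]
and flatness says exactly that $\sum_\omega N_\omega^2\preceq I$. So $d^{(i-2)/2}N_\omega$ is admissible for uniform $\omega$. Let $h_\omega=\pE_y[v^\top N_\omega v]$. SoS proves that the square of a flat form is at most $1$, and therefore that $\sum_\omega(v_\omega F')^2\le1$. As before, replacing every $v^\top N_\omega v$ by $h_\omega$ costs at most $\eta$ for $v$ and at most $\eta$ for $u$. Since $\sum_\omega h_\omega^2\le\pE_y\sum_\omega v^\top N_\omega^2v\le1$, the form $\sum_\omega h_\omega v_\omega$ is flat, or is a constant in $[-1,1]$. The degree has dropped by two, and the claim follows.

The moment $\E\ip{X,v}^j$ is the sum of $\prod_{B\in\pi}\kappa_{|B|}(v)$ over the partitions $\pi$ of $[j]$. So Theorem~\ref{thm:round}(i) holds for $X$ with error $O_{j,K}(r^{-1/2})$.

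It remains to replace Lemma~\ref{lem:box}. Comparing power series gives $\E\cosh(\ip{X,u}/2K)\le\exp(\sum_{j\ge1}2^{-j})=e$ for every unit vector $u$. Let $f:\R\to[0,1]$ be even and continuous, equal to $1$ for $|z|\le\delta$ and to $0$ for $|z|\ge\delta+\gamma$. By Bernstein's weighted approximation theorem, for every $\eps'>0$ there is an even polynomial $g$ with $|f(z)-g(z)|\le\eps'e^{|z|/4K}$ on $\R$. For small $\eps'$, put $p=g^2/(1-\eps'e^{\delta/4K})^2$. Then $p\ge0$, $p\ge1$ on $[-\delta,\delta]$, and
\[
\E\,p(\ip{X,u})\le\frac{\big(\Pr[|\ip{X,u}|\le\delta+\gamma]^{1/2}+\eps'\sqrt{2e}\big)^2}{(1-\eps'e^{\delta/4K})^2}\le\Pr\big[|\ip{X,u}|\le\delta+\gamma\big]+3\eps_0 .
\]
The polynomial $p$ does not depend on $d$, and $\E|X|^{2j}=O_{j,K}(d^j)$. The proof of Theorem~\ref{thm:main} now applies with $k=\deg p$ and $r$ large enough.
\end{proof}

\begin{lemma}
A centered vector $X$ has $O(K)$-flat cumulants in each of the following cases.
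\begin{enumerate}
\item Its coordinates are independent and satisfy $\E e^{|X_i|/K}\le2$.
\item It satisfies the Poincar\'e inequality $\operatorname{Var}f(X)\le K^2\,\E|\nabla f(X)|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $\kappa_j$ is diagonal. Its entries are at most $j!\,O(K)^j$ in absolute value, by Cauchy's estimate for $\log\E e^{zX_i}$ on a disc of radius $\Omega(1/K)$.

For the second case we follow the moment argument of Kothari and Steinhardt (see~\cite{KSS18}). The Poincar\'e inequality implies that $\E e^{\ip{\xi,X}}$ is finite near $\xi=0$. Let $P_j(x)$ be the $j$th derivative tensor of $\xi\mapsto e^{\ip{\xi,x}}/\E e^{\ip{\xi,X}}$ at $0$. Then $\E P_j(X)=0$ for $j\ge1$. For a symmetric tensor $H$ with slices $H_a$, we have $\partial_{x_a}\ip{H,P_j}=j\ip{H_a,P_{j-1}}$. By induction, $\E\ip{H,P_j(X)}^2\le(j!\,K^j)^2\|H\|_F^2$. For a unit vector $b$, it follows that
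\[
\ip{\kappa_{j+1},b\otimes H}=\E\big[\ip{b,X}\ip{H,P_j(X)}\big]\le j!\,K^{j+1}\|H\|_F .\qedhere
\]
\end{proof}

The first case contains the product distributions of~\cite{BKRTV24}. The second contains their other examples, the uniform distributions on $\ell_p$ balls in isotropic position. Indeed, by the recent proof of the Kannan--Lov\'asz--Simonovits conjecture (see~\cite{BKL26}), it contains every isotropic log-concave distribution with $K=O(1)$.

\end{document}
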